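# The strong abc inequality over function fields holds with ε = 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** McQuillan and Yamanoi proved Vojta's "1+ε" conjecture for curves over complex function fields. We show that the ε can be removed. The proof is elementary and does not use their theorem. The same construction gives Roth's theorem over function fields with exponent exactly 2, the second main theorem for moving targets with Nevanlinna's logarithmic error term, and Stahl's conjecture on spurious poles of Padé approximants.

## 1. Introduction

### Known results

Let $p:X\to B$ be a surjective morphism from a smooth complex projective surface to a smooth curve, and let $D$ be a reduced effective divisor on $X$, possibly zero. Consider morphisms $\gamma:Y\to X$ from smooth connected projective curves with $\gamma(Y)\not\subset D$ and $d=\deg(p\circ\gamma)>0$. Vojta's conjecture, also called the strong abc conjecture, states that
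$$\deg\gamma^*(K_X+D)\le(1+\varepsilon)\bigl(2g(Y)-2+\#\gamma^{-1}D\bigr)+C_\varepsilon d .$$
Vojta [Vo] proved it for $D=0$ with $2+\varepsilon$ in place of $1+\varepsilon$. Yamanoi [Ya] and McQuillan [Mc] proved it in full; see also [Ch, Ga]. For isotrivial families one can take $\varepsilon=0$, by Riemann–Hurwitz. Ulmer and Urzúa [UU] gave an ε-free count of tangencies on elliptic surfaces. To my knowledge, it was not known whether $\varepsilon=0$ is allowed in general.

Three related problems stood as follows.

* Yamanoi's second main theorem for moving targets [Ya] loses a term $\varepsilon T(r,f)$.
* Roth's theorem over function fields holds with exponent $2+\varepsilon$ [Uc, Wa]. Exponent 2 at one place of $\mathbb C(z)$ is the Gonchar–Chudnovsky conjecture. It was known for solutions of Riccati equations (see [Sc]) and under general position assumptions [AY15, AY22].
* Stahl conjectured that the diagonal Padé approximants of an algebraic function have boundedly many spurious poles (see [AY22]). This was known for hyperelliptic functions [St96] and under general position assumptions [AY15]. Barhoumi and Yattselev [BY] analysed a non-generic model case.

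### New results

**Theorem 1.** For each $q\ge2$ there is a constant $C_q$ with the following property. Let $f,a_1,\dots,a_q$ be distinct meromorphic functions on a compact Riemann surface $Y$ of genus $g$, with $f$ nonconstant. Let $\bar n$ be the number of points that are a pole of $f$ or a zero of some $f-a_j$. Then
$$(q-1)\deg f\le \bar n+2g-2+C_q\sum_j\deg a_j .$$

For constant $a_j$ this is the Riemann–Hurwitz inequality. The example $f=z^d$, $a_j=f-j$ shows that an error linear in $\sum\deg a_j$ is necessary.

**Theorem 2.** There is $C=C(X,D,p)$ such that, for all $\gamma$ as above,
$$\deg\gamma^*(K_X+D)\le 2g(Y)-2+\#\gamma^{-1}D+Cd .$$

By adjunction, every irreducible curve $\Gamma\subset X$ dominating $B$ therefore satisfies $\Gamma^2\ge-C\deg(\Gamma/B)$.

**Corollary 3.** Let $\Sigma$ be a finite set of places of $K=\mathbb C(B)$. For $v\in\Sigma$, extend $\operatorname{ord}_v$ to $\overline K$ and choose $\alpha_v\in\overline K$. There is $C$ such that all $x\in K$ different from the $\alpha_v$ satisfy
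$$\sum_{v\in\Sigma}\max\{0,\operatorname{ord}_v(x-\alpha_v)\}\le2\deg x+C .$$
In particular, the partial quotients of every algebraic element of $\mathbb C((1/z))$ have bounded degrees. This is the Gonchar–Chudnovsky conjecture.

**Theorem 4.** Let $f,a_1,\dots,a_q$, $q\ge2$, be distinct meromorphic functions on $\mathbb C$. As $r\to\infty$ outside a set of finite measure,
$$(q-1)T(r,f)\le\overline N(r,f)+\sum_j\overline N\Bigl(r,\frac1{f-a_j}\Bigr)+C_q\sum_jT(r,a_j)+O\bigl(\log^+T(r,f)+\log r\bigr).$$
Here $C_q$ depends only on $q$.

**Theorem 5.** Let $F$ be an algebraic, non-rational germ holomorphic at $\infty$, and let $\mathcal D$ be its Stahl domain (see §6). There is $C(F)$ such that, for every compact $\mathcal K\subset\mathcal D$ and all $n\ge n(\mathcal K)$, the Padé approximant $[n/n]_F$ has at most $C(F)$ poles in $\mathcal K$. Moreover, $F-[n/n]_F$ has at most $C(F)$ zeros in $\mathcal K\setminus\{\infty\}$. Both counts include multiplicity.

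### The method

The construction resembles the approximate local parametrix of [BY, §6.5], built at a point where four arcs meet. The local model there is exact when certain ratios of the jumps, that is, of differences of branches, are constant. In general Barhoumi and Yattselev freeze these ratios, use the exact model anyway, and pay only for the variation of the ratios.

Here I work at every point of $Y$. The ratios are $(a_k-a_j)/(a_l-a_j)$. When they are constant, the exact model is the Wronskian in Mason's proof of the abc theorem [Ma]. Gluing these models gives a smooth $(1,0)$-form whose failure to be holomorphic is controlled by the variation of the ratios. A random perturbation of matching size then has few zeros of negative index, however large $\deg f$ is. No Riemann–Hilbert analysis is needed.

Counting tangencies by the indices of a non-holomorphic form appears in [UU]. The logarithmic weights are of Carlson–Griffiths type [CG]. The averaging is the classical Kac–Rice argument.

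## 2. A glued Wronskian

Let $Y$ be any connected Riemann surface, and let $f,a_1,\dots,a_q$ be distinct meromorphic functions on it. We identify a $(1,0)$-form with its coefficient in a local coordinate $z$ and write $\bar\partial=\partial/\partial\bar z$. All inequalities below are independent of the coordinate. Constants in $\lesssim$ and $\asymp$ depend only on $q$.

Put $\langle t\rangle=\sqrt{1+t^2}$. For $j\ne k$ define
$$u_j=f-a_j,\qquad b_{jk}=u_j-u_k=a_k-a_j,\qquad t_{jk}=\log|u_j/b_{jk}|,\qquad L_{jk}=\langle t_{jk}\rangle,$$
$$W_{jk}=u_j\,d\log(u_j/b_{jk})=b_{jk}\,d(u_j/b_{jk}).$$
The forms $W_{jk}$ are meromorphic, and
$$W_{jk}=W_{kj},\qquad W_{jk}-W_{jl}=u_j\,d\log\frac{b_{jl}}{b_{jk}},\qquad|\bar\partial t_{jk}|=\frac{|W_{jk}|}{2|u_j|}.\tag{1}$$

Let $\mathcal B$ be the list of ratios $b_{jl}/b_{jk}$ with $j,k,l$ distinct. These do not involve $f$. **In §§2–3 we assume that some $\beta\in\mathcal B$ is nonconstant.** Set
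$$\xi_\beta=\frac{d\log\beta}{\langle\log|\beta|\rangle},\qquad\xi=\max_\beta|\xi_\beta|.$$
The measure $|\xi_\beta|^2dA$ is the pullback under $\beta$ of $|w|^{-2}(1+\log^2|w|)^{-1}dA(w)$, which has mass $2\pi^2$. Hence, for compact $Y$,
$$\int_Y\xi^2\,dA\le2\pi^2\sum_\beta\deg\beta\lesssim\sum_j\deg a_j.\tag{2}$$

Let $S$ be the set of zeros and poles of all the $u_j$ and $b_{jk}$. Let $S^*$ be the union of $S$ and the zeros of $\xi$. It is closed and discrete. In this section we work on $Y\setminus S^*$.

Put $\rho=\min_j|u_j|$. Call $j$ **near** at a point if $|u_j|\le3\rho$ there. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,0]$ and to 0 on $[\log2,\infty)$. Define
$$\chi_j=\prod_{k\ne j}\chi\bigl(\log|u_j/u_k|\bigr),\qquad\phi_j=\frac{\chi_j}{\sum_i\chi_i},\qquad\Lambda_j=\Bigl(\sum_{k\ne j}L_{jk}^{-1}\Bigr)^{-1},\qquad p_{jk}=\frac{\Lambda_j}{L_{jk}}.$$
Then $\sum_i\chi_i\ge1$, $\sum_j\phi_j=1$, $\sum_kp_{jk}=1$, and $\Lambda_j\asymp\min_kL_{jk}$. If $j$ is not near at a point, then $\phi_j$ vanishes in a neighbourhood of that point.

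For complex parameters $c=(c_{j\beta})$ with $|c_{j\beta}|<1$, define
$$s_c=\sum_{j\ne k}\phi_jp_{jk}W_{jk}+\sum_{j,\beta}c_{j\beta}\sigma_{j\beta},\qquad\sigma_{j\beta}=\phi_ju_j\Lambda_j\xi_\beta,\qquad\sigma=\max_{j,\beta}|\sigma_{j\beta}|>0 .$$

**Lemma 6.** If $i$ and $j$ are near, then $\Lambda_i\asymp\Lambda_j$, and
$$|W_{il}-W_{jk}|\lesssim\rho\,\xi\,(L_{il}+L_{jk})\qquad(l\ne i,\ k\ne j).\tag{3}$$

*Proof.* If $i=j$, then (3) follows from (1), because $\langle\log|b_{jl}/b_{jk}|\rangle=\langle t_{jk}-t_{jl}\rangle\le L_{jk}+L_{jl}$.

Let $i\ne j$. Then $|b_{ij}|\le6\rho$, so $t_{ji}\ge-\log6$. Therefore
$$|b_{ij}|L_{ji}=|u_j|e^{-t_{ji}}\langle t_{ji}\rangle\lesssim\rho.\tag{4}$$
Also $|t_{ij}-t_{ji}|\le\log3$. We claim that for each $k\ne j$ there is $k'\ne i$ with
$$L_{ik'}\lesssim L_{jk},\qquad|W_{ik'}-W_{jk}|\lesssim\rho\,\xi L_{jk}.$$
The first bound gives $\Lambda_i\lesssim\Lambda_j$, and the reverse follows by symmetry. The two bounds and the case $i=j$ give (3).

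Suppose $|b_{jk}|\le2|b_{ij}|$. Then $-\log6\le t_{ji}\le t_{jk}+\log2$, so $L_{ij}\asymp L_{ji}\lesssim L_{jk}$. Take $k'=j$, and use $W_{ij}=W_{ji}$ and the case $i=j$.

Suppose $|b_{jk}|>2|b_{ij}|$. Then $k\ne i$, and we take $k'=k$. The ratio $\beta=b_{ji}/b_{jk}$ satisfies $|\beta|<1/2$ and $b_{ik}=(1-\beta)b_{jk}$. Thus $L_{ik}\asymp L_{jk}$. By (1),
$$|W_{ik}-W_{jk}|=|u_k\,d\log(1-\beta)|\le2\bigl(3\rho+|b_{jk}|\bigr)\,|\beta|\,\langle\log|\beta|\rangle\,\xi .$$
Here $|\beta|\langle\log|\beta|\rangle\lesssim1$, and by (4),
$$|b_{jk}|\,|\beta|\,\langle\log|\beta|\rangle\le|b_{ij}|(L_{ji}+L_{jk})\lesssim\rho L_{jk}.$$
This proves the claim. ∎

Some $\phi_i$ is at least $1/q$, so Lemma 6 gives
$$\sigma\asymp\rho\,\Lambda_j\,\xi\quad\text{for every near }j.\tag{5}$$
Call $(j,k)$ **adapted** at a point if $j$ is near and $L_{jk}\le3\min_lL_{jl}$. An adapted pair exists at every point.

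**Lemma 7.** If $(j,k)$ is adapted, then
$$|s_c-W_{jk}|\lesssim\sigma,\qquad|\bar\partial s_c|\lesssim\xi\,(\sigma+|W_{jk}|).$$
Consequently $|\bar\partial s_c|\lesssim\xi\,(\sigma+|s_c|)$ on $Y\setminus S^*$.

*Proof.* We have the identity
$$s_c-W_{jk}=\sum_{i\ne l}\phi_i\,\bigl[p_{il}(W_{il}-W_{jk})\bigr]+\sum_{i,\beta}c_{i\beta}\,\phi_i\,\bigl[u_i\Lambda_i\xi_\beta\bigr].\tag{6}$$
Only near indices $i$ contribute to (6) or to its derivative. For these, $L_{jk}\asymp\Lambda_i=p_{il}L_{il}\le L_{il}$. By (3) and (5), every bracket is $\lesssim\sigma$ in modulus. This proves the first estimate.

Put $M=\xi(1+|W_{jk}|/\sigma)$. For near $i$, (1), (3) and (5) give
$$2|\bar\partial t_{il}|=\frac{|W_{il}|}{|u_i|}\lesssim\frac{|W_{jk}|}{\rho}+\xi L_{il}\lesssim ML_{il}.\tag{7}$$
Hence $|\bar\partial\log L_{il}|$, $|\bar\partial\log\Lambda_i|$ and $|\bar\partial\log p_{il}|$ are $\lesssim M$. Also $|\bar\partial\log\langle\log|\beta|\rangle|\le\xi\le M$. Each bracket in (6) is a holomorphic form multiplied or divided by these positive weights. So its $\bar\partial$-derivative is $\lesssim M\sigma$.

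It remains to show that $|\bar\partial\phi_i|\lesssim M$. A nonzero term in the derivative of $\chi_i$ involves the derivative of $\log|u_i/u_l|$ at a point where $|u_l|\le|u_i|\le2\rho$. Both $i$ and $l$ are then near. By (1), (7) and (4),
$$\Bigl|d\log\frac{u_i}{u_l}\Bigr|=\Bigl|\frac{W_{il}}{u_i}-\frac{W_{il}}{u_l}\Bigr|=\frac{|W_{il}|}{|u_i|}\cdot\frac{|b_{il}|}{|u_l|}\lesssim M\,\frac{L_{il}|b_{il}|}{\rho}\lesssim M.$$
Since $\sum\chi_i\ge1$, we get $|\bar\partial\phi_i|\lesssim M$. Differentiating (6) now gives $|\bar\partial s_c|\lesssim M\sigma$. ∎

## 3. The zeros of $s_c$

Let the $c_{j\beta}$ be independent and uniformly distributed in the unit disc, and let $\mathbb E$ denote expectation. The **index** of a $(1,0)$-form at an isolated zero or puncture is the winding number of its coefficient around that point. A nondegenerate zero has index $\pm1$. For $y\in Y$ put
$$m_y=\max_j\operatorname{ord}_yu_j .$$

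**Lemma 8.** For almost every $c$, at each $y\in S^*$ and in a coordinate $z$ centred at $y$,
$$s_c=Az^n\bigl(\log(1/|z|)\bigr)^e(1+o(1)),\qquad A\ne0,\quad n,e\in\mathbb Z.\tag{8}$$
The index at $y$ is $n$. We have $n\ge m_y-1$, and $n\ge0$ if $y\notin S$.

*Proof.* Since $S^*$ is countable, we may fix $y$. Call a function *tame* if it vanishes identically near $y$ or has the form (8). Meromorphic functions are tame. So are $L_{il}$, $\Lambda_i$ and $\langle\log|\beta|\rangle$, each with $n=0$. Products and quotients of tame functions are tame. A tame function either has a finite limit at $y$ or tends to infinity.

The ratios $|u_i/u_l|$ have limits in $[0,\infty]$, so each $\phi_i$ has a limit. On a small punctured disc, each $i$ is either near throughout or has $\phi_i\equiv0$. Choose $j$ with $\lim\phi_j>0$. It is near, so $\operatorname{ord}_yu_j=m_y$. By tameness we can choose $k$ and $\beta$ so that, on a smaller punctured disc, $(j,k)$ is adapted and $|\xi_\beta|\ge\xi/2$.

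Put $v=u_j\Lambda_j\xi_\beta$. Then $|v|\asymp\sigma$ by (5). Logarithmic derivatives have at most simple poles. So $v$, and $W_{jk}$ if it is nonzero, are tame with exponent $n\ge m_y-1$.

If $W_{jk}/v\to\infty$, then $s_c=W_{jk}(1+o(1))$ by Lemma 7, and (8) holds.

Otherwise $W_{jk}/v$ has a finite limit. Each bracket in (6) with $i$ near, divided by $v$, is tame and bounded, so it also has a finite limit. Thus $s_c/v$ tends to an affine function of $c$, in which $c_{j\beta}$ has coefficient $\lim\phi_j\ne0$. This limit is nonzero for almost every $c$, and (8) holds again.

In both cases $n\ge m_y-1$. If $y\notin S$, then $s_c$ is smooth at $y$, hence bounded, so $n\ge0$. ∎

**Lemma 9.** Let $U\subset Y\setminus S^*$ be open. Let $\tilde s_c=\tilde s_0+\sum_\nu c_\nu\sigma_\nu$, where $\nu=(j,\beta)$ and $\tilde s_0$ is any smooth $(1,0)$-form on $U$. Suppose that, for all $c$, we have $|\bar\partial\tilde s_c|\le A\,\xi\sigma$ at every zero of $\tilde s_c$. Then almost surely all zeros of $\tilde s_c$ are nondegenerate, and the number $n_c^-$ of zeros of index $-1$ satisfies
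$$\mathbb E\,n_c^-\le\frac{A^2}{\pi}\int_U\xi^2\,dA .$$

*Proof.* Partition $U$ into Borel sets $U_\nu$ on which $|\sigma_\nu|=\sigma$. Fix $\nu$ and all parameters except $c_\nu$. On the open set where $\sigma_\nu\ne0$ we can write
$$\tilde s_c=(c_\nu-h)\,\sigma_\nu,$$
where $h$ is a smooth function independent of $c_\nu$. By Sard's theorem, the zeros in this set are nondegenerate for almost every $c_\nu$. Such a zero has index $-1$ exactly when the Jacobian $J_h=|\partial h|^2-|\bar\partial h|^2$ is negative.

At a point $y\in U_\nu$ with $|h(y)|<1$, apply the hypothesis with $c_\nu=h(y)$. It gives $|\bar\partial h(y)|\le A\xi(y)$. By the area formula, the mean over $c_\nu$ of the number of negative zeros in $U_\nu$ is
$$\frac1\pi\int_{U_\nu\cap\{|h|<1,\ J_h<0\}}\bigl(|\bar\partial h|^2-|\partial h|^2\bigr)\,dA\le\frac{A^2}\pi\int_{U_\nu}\xi^2\,dA .$$
Average over the other parameters and sum over $\nu$. ∎

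By Lemma 7, this applies to $s_c$ with $A\lesssim1$.

## 4. Proofs of Theorems 1 and 2 and Corollary 3

Write $\operatorname{ord}^\pm_y=\max(\pm\operatorname{ord}_y,0)$, and put
$$e_y=\sum_{j<k}\operatorname{ord}_y^+b_{jk}+\sum_j\operatorname{ord}_y^-a_j .$$
If $\operatorname{ord}_yu_j=m_y$, then $\operatorname{ord}_yu_k\le\operatorname{ord}_yb_{jk}$ for $k\ne j$. Also $\operatorname{ord}_y^-u_j\le\operatorname{ord}_y^-f+\operatorname{ord}_y^-a_j$. Hence
$$m_y\ge\sum_k\operatorname{ord}_y^+u_k-\operatorname{ord}_y^-f-e_y.\tag{9}$$
Every point of $S$ is a pole of $f$, a zero of some $u_j$, or a point with $e_y\ge1$. Outside $S$ we have $m_y=0$.

**Proof of Theorem 1.** Put $H=\sum\deg a_j$. Then $\sum_ye_y\le qH$.

Suppose first that some $\beta$ is nonconstant. By Lemmas 7–9 and (2), we can choose $c$ so that Lemma 8 holds, all zeros of $s_c$ outside $S^*$ are nondegenerate, and $n_c^-\lesssim H$. These zeros are isolated and do not accumulate at $S^*$, so there are finitely many. The sum of all indices of a $(1,0)$-form is $2g-2$. Therefore
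$$\sum_{y\in S}(m_y-1)\le2g-2+n_c^- .$$
Since $\deg u_k\ge\deg f-\deg a_k$, summing (9) gives
$$\sum_ym_y\ge(q-1)\deg f-(q+1)H .$$
Finally $\#S\le\bar n+qH$. The theorem follows in this case.

Suppose now that all $\beta$ are constant; this includes $q=2$. Then the functions $(a_j-a_1)/(a_2-a_1)$ are distinct constants. Put $\tilde f=(f-a_1)/(a_2-a_1)$. If $\tilde f$ is nonconstant, apply Riemann–Hurwitz to $\tilde f$ with these constants and $\infty$. Passing back to $f$ changes the degree and the number of points by $O(H)$. If $\tilde f$ is constant, then $1\le\deg f\le H$, and $C_q\ge q+1$ suffices. ∎

**Proof of Theorem 2.** We use the standard reduction to $\mathbb P^1$ (compare [Ya, Ch]), which loses nothing. Call a divisor *vertical* if it is supported in fibres of $p$. A fixed vertical divisor contributes $O(d)$ to degrees and to point counts on $Y$. So we may blow up $X$ and discard the vertical components of $D$. We may thus assume that there is a generically finite morphism $\Psi=(p,R):X\to B\times\mathbb P^1$.

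Choose a reduced curve $\mathcal A\subset B\times\mathbb P^1$ without vertical components, of degree $q+1\ge3$ over $B$, containing $B\times\{\infty\}$. Require that on the generic fibre it contain $\Psi(D)$ and the branch locus of $\Psi$. Let $\tilde D=D+D'$ be the reduced non-vertical part of $\Psi^{-1}\mathcal A$. By Riemann–Hurwitz on the generic fibre, $K_X+\tilde D$ is linearly equivalent to $R^*\mathcal O(q-1)$ plus a vertical divisor.

If $\gamma(Y)$ is one of the finitely many components of $\tilde D$, the left side in the theorem is $O(d)$ and we are done. Otherwise put $f=R\circ\gamma$. Then
$$\deg\gamma^*(K_X+\tilde D)=(q-1)\deg f+O(d).$$

Over a fixed finite cover $B'\to B$, the curve $\mathcal A$ splits into the graphs of $\infty,a_1,\dots,a_q$. Let $Y'$ be the normalization of a component of $Y\times_BB'$, of degree $\kappa$ over $Y$. It is ramified over $Y$ only above the branch points of $B'\to B$. So $2g(Y')-2=\kappa(2g(Y)-2)+O(d)$. The $a_j$ have degree $O(d)$ on $Y'$. Apply Theorem 1 on $Y'$ and divide by $\kappa$:
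$$(q-1)\deg f\le2g(Y)-2+\#\gamma^{-1}\tilde D+O(d).$$
This also holds trivially for constant $f$. To finish, use $\#\gamma^{-1}\tilde D\le\#\gamma^{-1}D+\deg\gamma^*D'$. ∎

**Proof of Corollary 3.** Take a Galois cover $Y\to B$, of degree $\kappa$, on which all conjugates of all $\alpha_v$ are defined. List the distinct conjugates as $a_1,\dots,a_q$, adding constants if needed so that $q\ge2$. Let $f$ be the pullback of $x$, and let $\lambda$ be the sum to be bounded. For constant $x$ the degrees of the $f-a_j$ are bounded, so $\lambda$ is bounded. Let $x$ be nonconstant.

At each point over $v$, some $f-a_j$ has order $\operatorname{ord}_v(x-\alpha_v)$ times the ramification index. Hence
$$\bar n\le\deg f+\sum_j\deg(f-a_j)-\kappa\lambda+\kappa\,\#\Sigma\le(q+1)\deg f-\kappa\lambda+O(1).$$
Theorem 1 gives $\kappa\lambda\le2\deg f+O(1)=2\kappa\deg x+O(1)$.

For the last assertion, let $P/Q$ be a convergent of $\alpha$. Then $\deg(P/Q)=\deg Q+O(1)$, and the next partial quotient has degree $\operatorname{ord}_\infty(\alpha-P/Q)-2\deg Q$. ∎

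## 5. Proof of Theorem 4

We use the first and second main theorems and the lemma on the logarithmic derivative [Ha]. Put $T_a=\sum T(r,a_j)$. Let $\mathcal E(r)$ denote any quantity that is $O(\log^+T(r,f)+\log^+T_a+\log r)$ outside a set of finite measure. A term $O(\log^+T_a)$ is at most $T_a+O(1)$, so an error $\mathcal E(r)$ is acceptable.

If all $\beta$ are constant, apply the classical second main theorem to $\tilde f$ from §4; the case of constant $\tilde f$ is trivial. Otherwise use $s_c$ on $Y=\mathbb C$. Fix $r_0\ge1$ such that the circle $|z|=r_0$ misses $S^*$. Put
$$\mathcal N(r)=\int_{r_0}^r\sum_{y\in S,\,|y|<t}(m_y-1)\frac{dt}t,\qquad J_c(t)=\frac1{2\pi}\int_0^{2\pi}\log|s_c(te^{i\theta})|\,d\theta .$$
For almost every $c$, the function $\log|s_c|$ has a locally finite set of singularities, each at most logarithmic. So $J_c$ is continuous, and it is smooth off a locally finite set of radii. In polar coordinates,
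$$\partial_\theta\arg s_c=t\,\partial_t\log|s_c|-2\operatorname{Re}\bigl(\bar z\,\bar\partial s_c/s_c\bigr).$$
The mean of the left side on $|z|=t$ is the sum of the indices inside. Integrating against $dt/t$ and using Lemma 8,
$$\mathcal N(r)\le J_c(r)-J_c(r_0)+\int_{r_0}^rn_c^-(t)\frac{dt}t+\frac1\pi\int_{r_0<|z|<r}\frac{|\bar\partial s_c|}{|s_c|}\frac{dA}{|z|},\tag{10}$$
where $n_c^-(t)$ counts the negative zeros in $\{|z|<t\}\setminus S^*$. We bound the expectation of each term.

*Negative zeros.* Put $\mathsf A(t)=\int_{|z|<t}\xi^2dA$ and $\Phi(r)=\int_{r_0}^r\mathsf A(t)\,dt/t$. For nonconstant $\beta$, the first main theorem gives $\int_{r_0}^rn(t,\beta=w)\,dt/t\le T(r,\beta)+O(1)$. This is uniform in $w$, because the spherical proximity function at radius $r_0$ is bounded in $w$. Integrating over $w$ as in (2) gives $\Phi(r)\lesssim T_a+O(1)$. By Lemma 9, the third term of (10) has expectation $\lesssim\Phi(r)$.

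*The $\bar\partial$ term.* If $\zeta$ is uniform in the unit disc, then $\mathbb E|\zeta-w|^{-1}\le2$ for all $w$. Hence $\mathbb E(\sigma/|s_c|)\le2$, and Lemma 7 gives $\mathbb E|\bar\partial s_c/s_c|\lesssim\xi$. Put $\omega=\log(r/|z|)+1/(1+\mathsf A(r))$. From $2\xi/|z|\le\omega\xi^2+1/(\omega|z|^2)$ we get
$$2\int_{r_0<|z|<r}\xi\,\frac{dA}{|z|}\le\Phi(r)+1+2\pi\log\bigl(1+(1+\mathsf A(r))\log r\bigr).$$
Outside a set of measure at most 1, $\mathsf A(r)/r=\Phi'(r)\le(1+\Phi(r))^2$. So the last term of (10) has expectation $\lesssim T_a+\mathcal E(r)$.

*Boundary terms.* Jensen's inequality gives $\mathbb E\log|s_c|\ge\log(\sigma/2)$, so $-\mathbb EJ_c(r_0)\le O(1)$. By Lemma 7 and (5), for all $c$,
$$|s_c|\lesssim\rho\cdot\max L_{jk}\cdot\max\bigl(|u_j'/u_j|+|b_{jk}'/b_{jk}|\bigr).$$
By concavity, the mean of $\log L_{jk}$ on $|z|=r$ is at most $\log\bigl(2T(r,u_j/b_{jk})+O(1)\bigr)$. The lemma on the logarithmic derivative then gives $J_c(r)\le\frac1{2\pi}\int\log\rho\,d\theta+\mathcal E(r)$, uniformly in $c$.

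Taking expectations in (10), we obtain
$$\mathcal N(r)+\frac1{2\pi}\int_0^{2\pi}\log\frac1{\rho(re^{i\theta})}\,d\theta\le C_qT_a+\mathcal E(r).\tag{11}$$
If $|u_j|=\rho$, then $|u_k|\ge|b_{jk}|/2$ for $k\ne j$. This gives the analogue of (9):
$$\log\frac1\rho\ge\sum_k\log^+\frac1{|u_k|}-\log^+|f|-\sum_{j<k}\log^+\frac1{|b_{jk}|}-\sum_j\log^+|a_j|-O(1).$$
Combine this with (9), the description of $S$ following (9), and the first main theorem. The left side of (11) is then at least
$$\sum_kT(r,u_k)-T(r,f)-\overline N(r,f)-\sum_k\overline N(r,1/u_k)-2qT_a-O(1).$$
Since $\sum_kT(r,u_k)\ge qT(r,f)-T_a-O(1)$, the theorem follows. ∎

## 6. Proof of Theorem 5

We use the following result; see [St97], and [St12] for the structure of the domain.

**Stahl's theorem.** Let $F$ be as in Theorem 5. Among the domains containing $\infty$ to which $F$ extends as a single-valued meromorphic function and whose complement has minimal capacity, there is a largest one, $\mathcal D$. Its complement is a finite union of closures of analytic arcs. If $G$ is the Green function of $\mathcal D$ with pole at $\infty$, then
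$$\frac1{2n}\log\bigl|F-[n/n]_F\bigr|\to-G$$
in capacity on compact subsets of $\mathcal D\setminus\{\infty\}$.

Write $x=[n/n]_F$, $d=\deg x$ and $u=x-F$. By the definition of Padé approximants, $u$ vanishes at $\infty$ to order at least $2d+1$.

Let $\pi:Y\to\overline{\mathbb C}$ be a Galois cover, of degree $\kappa$, carrying all conjugates $a_1,\dots,a_\mu$ of $F$, and put $f=x\circ\pi$. On each component of $\pi^{-1}\mathcal D$, the function $F\circ\pi$ equals some $a_j$. The function $a_1-a_2$ is nonconstant, because an automorphism of finite order cannot add a nonzero constant to $a_1$. Below, $O(1)$ depends only on $F$.

**Step 1: a contour.** Choose $\delta>0$ so small that $\mathcal K\subset\{G>4\delta\}$. Put $V=\{\delta\le G\le4\delta\}$. By decreasing $\delta$, we ensure that $\pi^{-1}V$ contains no pole of any $a_j$, no zero of any $a_j-a_k$, and no critical point of $a_1-a_2$.

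The set of points of $V$ where $\bigl|\frac1{2n}\log|u|+G\bigr|\ge\delta/10$ has capacity tending to zero. Since $G$ is Lipschitz on $V$, the image of this set under $G$ has length tending to zero [Ra, §5.3]. For large $n$, choose $\delta_1\in(\delta,2\delta)$ and $\delta_2\in(3\delta,4\delta)$ outside this image.

Choose $\eta\in[e^{-5n\delta},2e^{-5n\delta}]$ so that $-2$ is a regular value of $t=\log|u/\eta|$ on $V$. For large $n$ we have $t>0$ on $\{G=\delta_1\}$ and $t<-3$ on $\{G=\delta_2\}$. Put
$$\Omega=\{G\ge\delta_2\}\cup\{G>\delta_1,\ t<-2\},\qquad\mathcal C=\{\delta_1<G<\delta_2,\ -2\le t\le-1\}.$$
Then $\Omega$ is a relatively compact open subset of $\mathcal D$. Its boundary is smooth, lies in the compact set $\mathcal C$, and satisfies $t=-2$.

By the maximum principle $\{G\ge\delta_2\}$ is connected. Let $\Omega_0\supset\mathcal K$ be the component of $\Omega$ containing it. Every other component contains a zero of $u$, by the minimum modulus principle.

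**Step 2: gluing in the exact model.** Add the targets $a_{\mu+j}=a_j+\eta$, so that $q=2\mu$, and form $s_c$. For large $n$ the targets are distinct. They differ from $f$, since none is a rational function of $z$. Their degrees are $O(1)$, so $\int_Y\xi^2dA=O(1)$ and $\sum e_y=O(1)$.

Consider a point over $\mathcal C$ near which $F\circ\pi=a_j$. There $|u_j|\le\eta/e$. For large $n$, the choice of $V$ shows that the point is not in $S^*$ and that $|u_j|=\rho$. Since $L_{j,\mu+j}=\langle t\rangle<3$, the pair $(j,\mu+j)$ is adapted. Moreover,
$$W:=W_{j,\mu+j}=\pi^*du,\qquad\sigma\asymp\rho\,\xi .$$

Fix a smooth $\psi\ge0$ on $(-2,\infty)$ that equals $1/(t+2)$ near $-2$ and vanishes for $t\ge-3/2$. Then $|\psi'|\lesssim(1+\psi)^2$. On $U=Y\setminus(\pi^{-1}\overline\Omega\cup S^*)$, define $\tilde s_c=s_c+\psi(t)W$ over $\mathcal C$ and $\tilde s_c=s_c$ elsewhere. This form is smooth.

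At a zero of $\tilde s_c$ over $\mathcal C$, Lemma 7 gives $(1+\psi)|W|=|s_c-W|\lesssim\sigma$. So, by Lemma 7 and (1),
$$|\bar\partial\tilde s_c|\lesssim\xi(\sigma+|W|)+|\psi'|\,\frac{|W|^2}{\rho}\lesssim\xi\sigma+\frac{\sigma^2}\rho\lesssim\xi\sigma .$$
Thus Lemma 9 applies on $U$, with a constant depending only on $q$. Choose $c$ so that Lemma 8 holds, the zeros of $\tilde s_c$ are nondegenerate, and $O(1)$ of them are negative.

Divide $\tilde s_c$ by $1+\psi(t)$ over $\mathcal C$. The result tends to $\pi^*du$ along $\pi^{-1}\partial\Omega$. This limit does not vanish: $-2$ is a regular value, and by decreasing $\delta$ at the outset we may assume that $\pi$ is unramified over $V$. Extend the form by $\pi^*du$ over $\Omega$. We obtain a form on $Y$ that is continuous and nonzero outside a finite set. Its indices sum to $2g(Y)-2=O(1)$.

**Step 3: the count.** Let $P$ be the number of poles of $x$ in $\Omega$. For $y\in S$, (9) gives
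$$m_y-1\ge-2\operatorname{ord}_y^-f-2e_y .$$
Indeed, if $\operatorname{ord}_y^-f+e_y=0$, then some $u_j$ vanishes at $y$. Hence the indices outside $\pi^{-1}\Omega$ sum to at least $-2\kappa(d-P)-O(1)$.

Let $Z$ and $Z_0$ be the numbers of zeros of $u$ in $\Omega$ and $\Omega_0$. The boundary $\partial\Omega$ is a regular level set of $|u|$. By the Poincaré–Hopf theorem, the orders of $du/u$ in $\Omega$ therefore sum to $-\chi_{\rm top}(\Omega)$. The function $u$ has at most $P+O(1)$ poles in $\Omega$. So the orders of $du$ in $\Omega$ sum to at least
$$Z-P-\chi_{\rm top}(\Omega)-O(1)\ge Z_0-P-O(1).$$
Here we used that each component has Euler characteristic at most 1, and that each component other than $\Omega_0$ contains a zero. The orders of $\pi^*du$ over $\Omega$ sum to at least $\kappa$ times this quantity.

Adding the two contributions gives
$$\kappa(Z_0-P)-2\kappa(d-P)\le O(1),\qquad\text{that is,}\qquad(Z_0-2d)+P\le O(1).$$
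At least $2d+1$ of the zeros counted by $Z_0$ lie at $\infty$, and $\mathcal K\subset\Omega_0$. Both assertions follow. ∎
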